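\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbf E}
\newcommand{\V}{\mathsf V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\fF}{\mathfrak F}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Stationary Euler flow with an arbitrarily small thermostat,\\ at and above the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
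\maketitle

\begin{abstract}
We study the Galerkin-truncated Euler equation on a large $d$-dimensional torus, at thermal equilibrium and in contact with a Langevin thermostat,
\[
\partial_t u=-\Pi(u\cdot\nabla u)-\gamma(-i\nabla)u+\sqrt{2\gamma(-i\nabla)}\,\Pi\xi\,.
\]
The symbol $\gamma$ may be arbitrarily small and may vanish outside an arbitrarily small open set of wave vectors, so that the large scales feel neither friction nor noise. We prove that the nonlinearity turns every such thermostat into a viscosity of the order predicted for Hamiltonian fluids. For $d=2$, the Green--Kubo viscosity and the diffusivity of a fluid particle are of order $\sqrt{\log t}$, and the Fourier mode $k$ relaxes at a rate of order $|k|^2\sqrt{\log(1/|k|)}$. For $d\ge3$ the same holds without the logarithms. The bounds are two-sided and uniform in the volume. They apply to the planar fractional stochastic Navier--Stokes equation with any exponent $\theta>1$, uniformly in the cut-off. If the thermostat grows stronger and wider, however slowly, while still vanishing at large scales, we also identify the planar scaling limit. It is a stochastic Stokes equation whose viscosity does not depend on the thermostat.
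\end{abstract}

\section{Introduction}

The incompressible Euler equation
\begin{equation}\label{e:euler}
\partial_t u+u\cdot\nabla u+\nabla p=0\,,\qquad \nabla\cdot u=0\,,
\end{equation}
describes a fluid without friction. Once truncated to finitely many Fourier modes, it preserves the Gaussian measure under which the energy is shared equally among them \cite{Lee}, and it becomes one of the simplest models of a fluid at thermal equilibrium. Its small scales are expected to act on the large ones as a viscosity \cite{CBDB}. For $d\geq3$ this viscosity should be finite. In the critical dimension $d=2$, the viscosity and the self-diffusion coefficient observed at time $t$ should both grow like $\sqrt{\log t}$ \cite{AW,WAG,FNS}.

For deterministic fluids these predictions are open (see \cite{Doy} for conditional bounds), and rigorous work has added a viscosity and a matching noise to \eqref{e:euler}. Cannizzaro and Kiedrowski \cite{CK} considered the planar equation with dissipation $(-\Delta)^\theta$, $\theta\in(0,1]$. They showed that the nonlinearity disappears at large scales if $\theta<1$, and that it survives at $\theta=1$ under a logarithmically vanishing coupling constant. The Gaussian limit in this weak coupling regime was found in \cite{KRYZ}, which also treats $d\geq3$ (see also \cite{JP}). At fixed coupling, logarithmic superdiffusivity is known for several other critical models \cite{Yau,LRY,CET,CHT,CMOW}, and so are some scaling limits \cite{ABK,CMT,CKM,Mou}. In all of these works the noise acts directly on the large scales and already makes them diffuse. The nonlinearity enhances a diffusion which was put in by hand.

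The goal of this paper is to remove that diffusion. Let $d\ge2$ and consider the torus of side $2\pi M$ and volume $\V=(2\pi M)^d$. For a cut-off $\Lambda\ge1$, we keep the wave vectors $k\in M^{-1}\Z^d$ with $0<|k|\le\Lambda$ and write $u(x)=\V^{-1/2}\sum_k u_ke^{ik\cdot x}$, where $k\cdot u_k=0$ and $u_{-k}=\overline{u_k}$. We study
\begin{equation}\label{e:main}
\dd u_k=-i\V^{-1/2}\sum_{p+q=k}(k\cdot u_p)\,\Pi_ku_q\,\dd t-\gamma(k)u_k\,\dd t+\sqrt{2\gamma(k)}\,\dd W_k\,.
\end{equation}
Here $\Pi_k$ is the projection on $k^\perp$, and the $W_k$ are complex Brownian motions, independent except for $W_{-k}=\overline{W_k}$, with $\Ex[W_k(t)\otimes\overline{W_k(t)}]=t\Pi_k$. The law $\mu$ of $(W_k(1))_k$, a truncated divergence-free white noise, is invariant, and $u$ will always be the stationary solution. A coupling constant can be absorbed into $\gamma$ by a change of time, so none is displayed. We are interested in the shear stress and in the position of a particle carried by the flow,
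\[
J(u)=\V^{-1/2}\int u^1(x)u^2(x)\,\dd x\,,\qquad \dot X_t=u(t,X_t)\,,\quad X_0=0\,,
\]
where $X_t\in\R^d$ is not reduced modulo the periods. The particle has no diffusivity of its own.

To see the difficulty, take $d=2$ and $\gamma(k)=|k|^{2\theta}$ with $\theta>1$, the range left aside in \cite{CK}. The equation is then well posed even without a cut-off \cite{GT}. However, a diffusive rescaling by $N$ multiplies the dissipation by $N^{2-2\theta}$, so no linear part is left at large scales. The usual estimate \cite{GJ} bounds the Green--Kubo integral with Laplace parameter $\kappa$ by $\int\dd q/(\kappa+2\gamma(q))$, which is of order $\kappa^{1/\theta-1}$. If $\gamma$ vanishes on an open set, it gives $1/\kappa$ and does not even exclude ballistic transport. We work under the following assumption.

\begin{assumption}\label{a:gamma}
Fix a non-empty open subset $\cO$ of the unit ball and an exponent $\theta>d/2$. The function $\gamma\geq0$ is even and, for some $\eps\in(0,1]$,
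\[
\gamma(k)\geq\eps\ \text{ on }\cO\,,\qquad \gamma(k)\le |k|^2/\eps\ \text{ for }|k|\le1\,,\qquad \gamma(k)\geq\eps|k|^{2\theta}\ \text{ for }1<|k|\le\Lambda\,.
\]
\end{assumption}

\begin{remark}
The last condition is void for $\Lambda=1$. The main example is $\Lambda=1$ and $\gamma=\eps\mathbf 1_{\cO\cup-\cO}$, with $\cO$ a small ball away from the origin. All modes but an arbitrarily small fraction then solve the truncated Euler equation exactly. The assumption also covers $\gamma=|k|^2$ with $\Lambda=1$, and $\gamma=|k|^{2\theta}$ with any $\Lambda$.
\end{remark}

For $r\in(0,1]$ set
\[
\ell(r)=\sqrt{1+\log(1/r)}\quad\text{if }d=2\,,\qquad \ell(r)=1\quad\text{if }d\ge3\,.
\]
Our first result determines the order of the two transport coefficients.

\begin{theorem}\label{thm:transport}
Under Assumption~\ref{a:gamma}, there are $C$ and $M_0$, depending only on $d,\theta,\cO$, such that for all $M\geq M_0$, $\Lambda\geq1$ and $\kappa\in(0,1]$
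\begin{equation}\label{e:GK}
\frac{\eps}{C}\,\ell\big(\sqrt\kappa\vee M^{-1}\big)\le\int_0^\infty e^{-\kappa t}\,\Ex[J(u(t))J(u(0))]\,\dd t\le\frac C\eps\,\ell\big(\sqrt\kappa\vee M^{-1}\big)\,.
\end{equation}
Moreover, for all $t\geq1$, both $Y_t=X_t$ and $Y_t=\int_0^tJ(u(s))\dd s$ satisfy
\begin{equation}\label{e:MSD}
\frac{\eps^3}{C}\,t\,\ell\big(t^{-1/2}\vee M^{-1}\big)\le\Ex|Y_t|^2\le\frac C\eps\,t\,\ell\big(t^{-1/2}\vee M^{-1}\big)\,.
\end{equation}
\end{theorem}

In the plane, the viscosity is therefore of order $\sqrt{\log t}$ until $t\approx M^2$, and then saturates at order $\sqrt{\log M}$. By \eqref{e:GK} it diverges even if the thermostat is switched off in the limit, as long as $\eps\,\ell(\sqrt\kappa\vee M^{-1})\to\infty$. In dimension three it stays bounded and bounded away from zero. The next theorem shows that this is the viscosity which the large scales actually feel.

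\begin{theorem}\label{thm:modes}
In the same setting, for every wave vector $k$ with $|k|\le1$ and every unit vector $e\in\R^d$ orthogonal to $k$,
\[
\frac\eps C\le\Big(\kappa+|k|^2\,\ell\big(|k|\vee\sqrt\kappa\big)\Big)\,\Re\int_0^\infty e^{-\kappa t}\,\Ex\Big[\overline{e\cdot u_k(0)}\;e\cdot u_k(t)\Big]\dd t\le\frac C\eps\,.
\]
\end{theorem}

Both theorems are proved in Section~\ref{s:bounds}. Together with \cite{CK}, they give the large-scale time scale of the planar fractional equation for all exponents. At length $N$ it is $N^{2\theta}$ for $\theta<1$, and $N^2/\sqrt{\log N}$ for every $\theta\ge1$. Since the constants depend on neither $M$ nor $\Lambda$, the bounds pass to any limit $M,\Lambda\to\infty$ along which the covariances converge.

Finally, we identify the scaling limit for thermostats which vary slowly with the scale of observation.

\begin{theorem}\label{thm:gauss}
Let $d=2$, $\Lambda=1$, $M=N$ and $\gamma(k)=\nu_0|k|^2\mathbf 1_{|k|\geq\delta}$, where $\nu_0=\nu_0(N)\to\infty$, $\delta=\delta(N)\in[1/N,1)$ and $\nu_0^6/\log(1/\delta)\to0$. Set $\nu_N=\sqrt{\log N/(8\pi)}$. Then the processes $U^N_n(t)=u_{n/N}(N^2t/\nu_N)$, $n\in\Z^2\setminus\{0\}$, converge jointly in finite-dimensional distributions to the stationary solution of the stochastic Stokes equation
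\begin{equation}\label{e:stokes}
\dd U_n=-|n|^2U_n\,\dd t+\sqrt2\,|n|\,\dd W_n\,.
\end{equation}
\end{theorem}

The proof is in Section~\ref{s:gauss}. The parameters $\nu_0$ and $1/\delta$ may diverge arbitrarily slowly, and neither appears in the limit. The value of $\nu_N$ is that of the one-loop computation in \cite{FNS}.

\begin{remark}
We do not treat $\gamma\equiv0$, and our constants degenerate as $\eps\to0$. For a fixed thermostat we obtain the exact order of the transport coefficients, but neither the prefactor nor the scaling limit. We expect the conclusion of Theorem~\ref{thm:gauss} to hold in that case as well.
\end{remark}

The main new ingredient is Proposition~\ref{p:hormander}, a quantitative H\"ormander-type estimate which is uniform in the volume. It says that, on a large class of polynomials, the resolvent can be estimated as if the equation had an ordinary viscosity. That noise spreads from mode to mode through the quadratic term is the basis of the ergodic theory of degenerately forced fluids on a fixed torus \cite{EM,Rom,HM}. Auxiliary functions which compensate for a degenerate symmetric part are familiar from hypocoercivity \cite{DMS} and from chains of oscillators \cite{BO}.

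We combine this estimate with a test function built by successive splittings of Fourier modes. It descends from the resolvent hierarchy of \cite{LQSY,Yau}, and more directly from the Ansatz and the separation of the generator into high- and low-frequency parts in \cite{CGT,CMT}; see \cite{CMOW} for a related construction. Here the separation is arranged so that the high-frequency part is a tree, and polynomials are graded by the number of modes per dyadic shell rather than by degree. This is what keeps iterated logarithms out of the bounds.

\subsection*{Notation}

We write $a\lesssim b$, or $a=O(b)$, if $|a|\le Cb$ with $C$ depending only on $d,\theta,\cO$ and on the integer $m$ introduced below. We write $a\asymp b$ if $a\lesssim b\lesssim a$. The scalar product and norm of the complex space $L^2(\mu)$ are $\la\cdot,\cdot\ra$ and $\|\cdot\|$, the former being linear in its second argument. Sums over wave vectors exclude the origin, so that for fixed $s<d$
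\begin{equation}\label{e:lattice}
\V^{-1}\sum_{|q|\le R}|q|^{-s}\lesssim R^{d-s}\qquad\text{for all }R>0\,.
\end{equation}

\subsection{Preliminaries on Wiener space analysis}

Choose a real orthonormal basis of each $k^\perp$, the same for $k$ and $-k$. A \emph{label} $\alpha=(k_\alpha,e_\alpha)$ is a wave vector together with a vector of this basis. We set $-\alpha=(-k_\alpha,e_\alpha)$ and $u_\alpha=e_\alpha\cdot u_{k_\alpha}$. A \emph{configuration} $c$ is a finite multiset of labels. Its elements are its \emph{legs}, and the length of the leg $\alpha$ is $|k_\alpha|$.

Let $|c\ra$ be the normalised Wick product of the $u_\alpha$, $\alpha\in c$. These vectors form an orthonormal basis of $L^2(\mu)$, and those with $n$ legs span the $n$-th Wiener chaos. Polynomials are their finite linear combinations, and we speak of the support of a polynomial as a set of configurations. The operator $a_\alpha=\partial/\partial u_\alpha$ removes a leg, its adjoint $a_\alpha^*$ adds one, and multiplication by $u_\alpha$ equals $a_\alpha^*+a_{-\alpha}$.

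A function of the configuration is identified with a diagonal operator. We will use
\[
S=\sum_{\alpha\in c}\gamma(k_\alpha)\,,\quad D=\sum_{\alpha\in c}|k_\alpha|^2\,,\quad P=\sum_{\alpha\in c}k_\alpha\,,\quad \rho=\max_{\alpha\in c}|k_\alpha|\,,\quad Q=\mathbf 1_{\rho\le1}\,.
\]
Let $\cC_m$ be the set of non-empty configurations with at most $m$ legs in each shell $2^{n-1}<|k|\le2^n$, $n\in\Z$. Let $\fF_m$ be the span of those $c\in\cC_m$ with $\rho(c)\le1$. The degree of an element of $\fF_m$ can be of order $\log M$. Nevertheless, summing a geometric series gives
\begin{equation}\label{e:lacunary}
|P|^2\lesssim D\asymp\rho^2\qquad\text{on }\cC_m\,.
\end{equation}

\section{The generator of the thermostatted equation}

In this section we describe the generator, bound its antisymmetric part, and show that the dissipation reaches every scale. Throughout, $\kappa\in(0,1]$.

\subsection{The operator $L$}

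We treat two processes together, distinguished by $\tau\in\{0,1\}$. For $\tau=0$ the process is $u$. For $\tau=1$ it is the field seen from the particle, $\tilde u(t,\cdot)=u(t,X_t+\cdot)$. The latter solves \eqref{e:main} with the additional drift $i(k\cdot\tilde u(t,0))\tilde u_k$ and with Brownian motions of the same law. Note that $X_t=\int_0^t\tilde u(s,0)\dd s$.

\begin{proposition}\label{p:gen}
Both processes are Markov and leave $\mu$ invariant. Polynomials belong to the domains of the generator $L$ on $L^2(\mu)$ and of its adjoint. On polynomials, $L=-S+B$ and $L^*=-S-B$, where $B=B_+-B_+^*$ and
\begin{equation}\label{e:Bplus}
B_+=\frac12\sum_{\alpha,\beta,\beta'}K^\alpha_{\beta\beta'}\,a^*_\beta a^*_{\beta'}a_\alpha+i\tau\V^{-1/2}\sum_\beta a_\beta^*\,(e_\beta\cdot P)\,,
\end{equation}
\[
K^\alpha_{\beta\beta'}=-i\V^{-1/2}\,\mathbf 1_{k_\beta+k_{\beta'}=k_\alpha}\big[(k_\alpha\cdot e_\beta)(e_\alpha\cdot e_{\beta'})+(k_\alpha\cdot e_{\beta'})(e_\alpha\cdot e_\beta)\big]\,.
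\]
\end{proposition}

\begin{proof}
The quadratic drift $B$ is a divergence-free vector field which conserves $\sum_k|u_k|^2$. Hence there is no explosion, the flow of $B$ preserves $\mu$, and $B$ is antisymmetric. The linear part is an Ornstein--Uhlenbeck process, reversible for $\mu$, with generator $-S$. The process is the limit of the scheme which alternates these two evolutions. So $\mu$ is invariant, and the adjoint semigroup is obtained by changing the sign of $B$. The statement on the domains follows from It\^o's formula.

Replacing each $u_\beta$ in the coefficients of $B$ by $a_\beta^*+a_{-\beta}$ gives terms which change the degree by $+1$, $-1$ and $-3$. The first is \eqref{e:Bplus}. By antisymmetry, the second is $-B_+^*$ and the third vanishes.
\end{proof}

The matrix elements of $B_+$ correspond to two kinds of \emph{moves} $c\to c'$. A \emph{splitting} replaces one leg by two new legs with the same total wave vector. An \emph{addition}, present only if $\tau=1$, creates one new leg. The empty configuration has no move, since there $P=0$. Every move satisfies $\rho(c')\geq\rho(c)/2$.

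Set $r(c)=\rho(c)\vee\sqrt\kappa$. For $d=2$, call a move \emph{sharp} if all its new legs have length in $[4r(c),1]$. For $d\geq3$, no move is called sharp. Let $B_+^\sharp$ be the part of $B_+$ made of sharp moves, and put
\[
B_+^\flat=B_+-B^\sharp_+\,,\qquad B^\sharp=B_+^\sharp-(B_+^\sharp)^*\,,\qquad B^\flat=B-B^\sharp\,.
\]

\subsection{Bounds on the nonlinearity}

The point of the next lemma is that its constants do not depend on the degree.

\begin{lemma}\label{l:bounds}
For $\psi\in\fF_m$, both $QB\psi$ and $QB^\flat\psi$ belong to $\fF_{m+2}$, and
\begin{align}
\|QB\psi\|&\lesssim\|\psi\|\,,\label{e:a}\\
\|S^{-1/2}(1-Q)B\psi\|&\lesssim\eps^{-1/2}\|D^{1/2}\psi\|\,,\label{e:b}\\
\|(\kappa+D)^{-1/2}QB^\flat\psi\|&\lesssim\|D^{1/2}\psi\|\,.\label{e:c}
\end{align}
\end{lemma}

\begin{proof}
The operator $B_+$ maps functions supported in $\cC_m$ to functions supported in $\cC_{m+2}$, and $B_+^*$ maps them to functions supported in $\cC_{m+1}$. This gives the first claim.

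For a move $c\to c'$ with $c\in\cC_m$, let $b(c,c')=\la c'|B_+|c\ra$ and let $q$ be the wave vector of its shortest new leg. We have $|b|\lesssim\V^{-1/2}|k|$ if a leg with wave vector $k$ is split, and $|b|\lesssim\V^{-1/2}|P(c)|$ for an addition. So, for fixed $c$ and $q$, the sum of $|b|^2$ over the moves is $O(D(c)/\V)$. For fixed $c'$, there are $O(n+1)$ moves ending at $c'$ whose $q$ lies $n$ shells below $\rho(c')$. Hence $\sum_{c\to c'}|q|/\rho(c')\lesssim1$.

Let $\hat B_+$ be the part of $B_+$ made of an arbitrary set of moves, and let $\omega\geq0$ be diagonal. By Cauchy--Schwarz with the weights $|q|/\rho(c')$, every $\varphi$ supported in $\cC_m$ satisfies
\begin{equation}\label{e:schur}
\|\omega^{1/2}\hat B_+\varphi\|^2\lesssim\sum_c|\la c|\varphi\ra|^2D(c)\Theta(c)\,,\qquad\Theta(c)=\V^{-1}\sum_q|q|^{-1}\sup\omega(c')\rho(c')\,.
\end{equation}
The supremum is over the chosen moves from $c$ with the given $q$. We apply this with several weights, using \eqref{e:lattice}, \eqref{e:lacunary} and $\rho(c')\geq|q|\vee\frac12\rho(c)$.

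For $\omega=Q$ we get $\Theta\lesssim1$, that is,
\begin{equation}\label{e:QB}
\|QB_+\varphi\|\lesssim\|D^{1/2}\varphi\|\,.
\end{equation}
Since $D\lesssim1$ on $\fF_m$ and $\fF_{m+1}$, this and its dual give \eqref{e:a}.

On $\{\rho>1\}$ we have $S\geq\eps\rho^{2\theta}$. For $\omega=\rho^{-2\theta}(1-Q)$ we get $\Theta\lesssim\V^{-1}\sum_q|q|^{-1}(1\vee|q|)^{1-2\theta}\lesssim1$, because $2\theta>d$. This is \eqref{e:b} for $B_+$. The function $(1-Q)B_+^*\psi$ is supported in $\{1<\rho\le2\}$ and depends only on the part of $\psi$ with $\rho>1/2$. The dual of \eqref{e:QB} therefore gives \eqref{e:b} for $B_+^*$.

We turn to \eqref{e:c}. If $d\geq3$, the weight $\omega=Q/D$ gives $\Theta\lesssim\V^{-1}\sum_{|q|\le1}|q|^{-2}\lesssim1$, and we conclude by duality. If $d=2$, a move which is not sharp and ends in $\{\rho\le1\}$ has $|q|<4r(c)$. For $\omega=Q/(\kappa+D)$ we have $\omega(c')\rho(c')\lesssim1/r(c)$, so $\Theta\lesssim1$. This is \eqref{e:c} for $B^\flat_+$. For $\omega=Q/D$ we have $\Theta\lesssim1+\log(r/\rho)$, so $D\Theta\lesssim r^2\lesssim\kappa+D$. Thus $\|D^{-1/2}QB_+^\flat\varphi\|\lesssim\|(\kappa+D)^{1/2}\varphi\|$ on $\fF_{m+1}$, and the dual of this bound is \eqref{e:c} for $(B_+^\flat)^*$.
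\end{proof}

\subsection{From the thermostat to all scales}

We first record which wave vectors can be reached from $\cO$. For a subset $Z$ of the closed unit ball, define a non-negative matrix on $k^\perp$ by
\[
y_Z(k)_{\alpha'\alpha}=\frac12\sum_{\beta,\beta':\ k_\beta,k_{\beta'}\in Z}\overline{K^{\alpha'}_{\beta\beta'}}K^\alpha_{\beta\beta'}\,,\qquad k_\alpha=k_{\alpha'}=k\,.
\]

\begin{lemma}\label{l:geom}
There are $c_0,\delta_*,M_0>0$ and sets $Z_0\subset Z_1\subset\dots\subset Z_n=\{\delta_*\le|k|\le1\}$, depending only on $d$ and $\cO$, with the following properties. We have $Z_0\subset\cO\cup-\cO$. Setting $Z_{n+1}=\{|k|\le1\}$, for all $M\geq M_0$ and $0\le i\le n$,
\[
y_{Z_i}(k)\geq c_0|k|^2\qquad\text{for every wave vector }k\in Z_{i+1}\setminus Z_i\,.
\]
\end{lemma}

\begin{proof}
The matrix $y_Z(k)$ is real and symmetric. For a real unit vector $e\perp k$ and $\hat k=k/|k|$, its quadratic form equals
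\[
\frac{|k|^2}{2\V}\sum_{p\in Z,\ k-p\in Z}\Phi(p)\,,\qquad\Phi(p)=\big|\Pi_p(\hat k\otimes e+e\otimes\hat k)\Pi_{k-p}\big|^2\,,
\]
where $|\cdot|$ is the Hilbert--Schmidt norm. Regard $k\in\R^d$ and the orthonormal pair $(\hat k,e)$ as independent parameters. Then $\Phi$ is a rational function of $p$. It is not identically zero, since its limit as $p\to\infty$ in a direction parallel to neither $\hat k$ nor $e$ is positive. So its integral over any ball is positive.

Suppose that $Z$ stays away from the origin and that $k$ ranges over a compact subset of $\operatorname{int}Z+\operatorname{int}Z$. By continuity, compactness and the convergence of Riemann sums, $y_Z(k)\geq c_0|k|^2$ for some $c_0>0$ and all large $M$.

Now choose an open ball in $\cO$, of radius $\eta$ and at distance at least $\eta$ from the origin. Let $Z_0$ be the union of this ball and its reflection. Set $\delta_*=\eta/3$ and
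\[
Z_i=Z_0\cup\{\delta_*\le|k|\le R_i\}\,,\qquad R_i=1\wedge(3/2)^{i-1}\eta\,,\qquad i\ge1\,,
\]
stopping at the first $n$ with $R_n=1$. The set $Z_0+Z_0$ contains $\{|k|\le\eta\}$, which settles $i=0$ and $i=n$. In the remaining cases $R_i\le|k|\le\frac32R_i$, so that $k/2\in\operatorname{int}Z_i$.
\end{proof}

From now on $M\geq M_0$. Call a non-zero polynomial $f$ \emph{admissible} if one of the following holds:
\begin{enumerate}
\item[(i)] $f$ belongs to the first chaos;
\item[(ii)] $\tau=0$ and $f=J$;
\item[(iii)] $\tau=0$ and $f=|c\ra$, with $c$ non-empty and $\rho(c)<\delta_*$.
\end{enumerate}
By reflection symmetry $J$ is centred, so it belongs to the second chaos and is supported in $\{P=0\}$. In case (ii), all polynomials below are understood to be supported in $\{P=0\}$. This property is preserved by every operator we use.

For admissible $f$, set
\[
w=(\kappa-L)^{-1}f\,,\qquad F=\Re\la f,w\ra\,.
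\]
The Hermitian form $\cE(\varphi,\psi)=\kappa\la\varphi,\psi\ra-\frac12\la\varphi,L\psi\ra-\frac12\la L\varphi,\psi\ra$ on the domain of $L$ satisfies $\cE(\varphi,\varphi)\geq\kappa\|\varphi\|^2$ and $\cE(w,w)=F>0$. If $\psi$ is a polynomial, Proposition~\ref{p:gen} gives $\cE(\varphi,\psi)=\la\varphi,(\kappa+S)\psi\ra$. Define the seminorm
\[
[\psi]=F^{-1/2}|\la w,\psi\ra|\,.
\]
Cauchy--Schwarz for $\cE$ and the equation for $w$ yield, for every polynomial $\psi$,
\begin{gather}
[\psi]\le\|(\kappa+S)^{-1/2}\psi\|\,,\label{e:bare}\\
\la w,(\kappa+S+B)\psi\ra=\la f,\psi\ra\,.\label{e:weak}
\end{gather}
These two facts are all we use about $w$. The next proposition allows us to replace $S$ by $D$ in \eqref{e:bare}.

\begin{proposition}\label{p:hormander}
For every admissible $f$ and every $\psi\in\fF_m$,
\[
[\psi]\lesssim\eps^{-1/2}\|(\kappa+D)^{-1/2}\psi\|\,.
\]
\end{proposition}

\begin{proof}
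A $Z$-leg is a leg whose wave vector lies in $Z$. We prove the following statement by induction on $i\le n$.
\begin{itemize}
\item[$(H_i)$] For every $m$, if $\psi\in\fF_m$ is supported on configurations with a $Z_i$-leg, then $[\psi]\lesssim\eps^{-1/2}\|\psi\|$.
\end{itemize}
The statement $(H_0)$ follows from \eqref{e:bare}, because $S\geq\eps$ on such configurations.

Assume $(H_i)$ and write $Z=Z_i$. Let $\Pi^Z$ be the projection on configurations with a $Z$-leg. Let $A^Z$ be the part of $B_+$ which splits a leg into two $Z$-legs, restricted to the range of $1-\Pi^Z$. The commutation relations give
\[
Y:=(A^Z)^*A^Z=\sum_{k\notin Z}\ \sum_{k_\alpha=k_{\alpha'}=k}y_Z(k)_{\alpha'\alpha}\,a^*_{\alpha'}a_\alpha\,.
\]
In particular, $Y$ does not change the wave vectors of the legs.

Take $\psi\in\fF_m$ with $\Pi^Z\psi=0$, supported on configurations which have a $Z_{i+1}$-leg. On these configurations $Y$ is invertible by Lemma~\ref{l:geom}. Put
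\[
h=A^ZY^{-1}\psi\in\fF_{m+2}\,,\qquad\text{so that}\qquad\|h\|^2=\la\psi,Y^{-1}\psi\ra\,.
\]
Every configuration in the support of $h$ has exactly two $Z$-legs. A splitting, an addition or the reverse of an addition removes at most one leg. So the only way for $B$ to remove both $Z$-legs is to merge them with each other. Hence $(1-\Pi^Z)Bh=-(A^Z)^*h=-\psi$. Since $Q\psi=\psi$, this can be written as
\begin{equation}\label{e:split}
\psi=-Bh+(1-Q)Bh+\Pi^ZQBh\,.
\end{equation}

Next, $\la f,h\ra=0$. In case (i), $h$ has at least two legs. In case (ii) it has at least three, because non-empty configurations with $P=0$ have at least two. In case (iii), $f$ has no $Z$-leg. Therefore \eqref{e:weak} and \eqref{e:bare} give
\[
[Bh]=[(\kappa+S)h]\le\|(\kappa+S)^{1/2}h\|\lesssim\eps^{-1/2}\|h\|\,,
\]
where we used $S\le D/\eps\lesssim1/\eps$ on $\fF_{m+2}$. The second term in \eqref{e:split} obeys the same bound by \eqref{e:bare} and \eqref{e:b}. So does the third, by \eqref{e:a} and by $(H_i)$ with $m+4$ in place of $m$. We have shown that
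\begin{equation}\label{e:step}
[\psi]\lesssim\eps^{-1/2}\la\psi,Y^{-1}\psi\ra^{1/2}\,.
\end{equation}

If $i<n$, then $Y\geq c_0\delta_*^2$ on the support of $\psi$. Together with $(H_i)$, this proves $(H_{i+1})$.

If $i=n$, then \eqref{e:step} applies to every $\psi\in\fF_m$ without $Z_n$-legs, and there $Y\geq c_0D$. Combining this with $(H_n)$ and $D\lesssim1$, we obtain $[\psi]\lesssim\eps^{-1/2}\|D^{-1/2}\psi\|$ on all of $\fF_m$. We use this bound for the part of $\psi$ where $D\geq\kappa$, and \eqref{e:bare} for the rest.
\end{proof}

\section{The equation at large scales}

Proposition~\ref{p:hormander} provides a viscosity of order one, which is the right order for $d\geq3$. In the plane, the logarithm comes from the sharp moves, and these can be resummed exactly.

\subsection{A test function}\label{s:tree}

In this subsection $d=2$, so a label is just a wave vector, and all configurations have $\rho\le1$. For a parameter $\nu_0\geq1$ define
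\[
\nu(r)=\Big(\nu_0^2+\frac{\log(1/r)}{8\pi}\Big)^{1/2}\,,\qquad\sigma=\frac{\sqrt{17}-1}2\,,\qquad\tilde D=D+\tau\sigma|P|^2\,,
\]
\[
G(c)=\kappa+\nu(r(c))\,\tilde D(c)\,.
\]
The function $\nu$ and the number $\sigma$ are chosen so that
\begin{equation}\label{e:ode}
\nu(r)-\nu(s)=\frac1{16\pi}\int_r^s\frac{\dd y}{y\,\nu(y)}\,,\qquad\sigma(1+\sigma)=4\,.
\end{equation}
For $s\in[\sqrt\kappa,1]$ and $\rho(c)\le s$, set
\[
\Sigma_s(c)=\sum_{c':\ \rho(c')\le s}\frac{|\la c'|B^\sharp_+|c\ra|^2}{G(c')}\,,\qquad E_s=G-\Sigma_s\,,\qquad E=E_1\,.
\]

\begin{lemma}\label{l:self}
On $\cC_m\cap\{\rho\le s\}$ we have $E_s=\kappa+\nu(s)\tilde D+O(D/\nu_0)$, uniformly in $\nu_0$.
\end{lemma}

\begin{proof}
Write $r=r(c)$, and note that $r\geq1/M$. Consider a sharp splitting of a leg $k$ into $q$ and $k-q$, and let $\phi$ be the angle between $k$ and $q$. The polarisations of the new legs agree up to a sign and an error $O(r/|q|)$. By \eqref{e:lacunary}, and since $P$ is unchanged,
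\[
\V|K|^2=|k|^2\big(\sin^22\phi+O(r/|q|)\big)\,,\qquad\frac1{G(c')}=\frac{1+O(r/|q|)}{2\nu(|q|)|q|^2}\,.
\]
The new labels are distinct and not already present in $c$. The contribution of the splittings to $\Sigma_s(c)$ is therefore the sum, over the legs of $c$ counted with multiplicity, of $\frac12\sum_q|K|^2/G(c')$.

The terms $O(r/|q|)$ contribute $O(|k|^2/\nu_0)$ to this sum. We make an error of the same order if we replace the sum by an integral over $r\le|q|\le s$. Indeed, the mesh is at most $r$, the function $\sin^22\phi/(\nu(|q|)|q|^2)$ has gradient $O(\nu_0^{-1}|q|^{-3})$, and the two domains differ by annuli of width $O(r)$. The integral is
\[
\frac{|k|^2}{2(2\pi)^2}\int_0^{2\pi}\sin^22\phi\,\dd\phi\int_r^s\frac{\dd y}{2y\,\nu(y)}=|k|^2\big(\nu(r)-\nu(s)\big)\,.
\]

For a sharp addition of a leg $q$, the squared matrix element is $\V^{-1}|P|^2\sin^2\phi$, where $\phi$ is now the angle between $P=P(c)$ and $q$. Moreover
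\[
\frac1{G(c')}=\frac{1+O(r/|q|)}{(1+\sigma)\nu(|q|)|q|^2}\,.
\]
In the same way, up to $O(|P|^2/\nu_0)$, the additions contribute
\[
\frac{\tau|P|^2}{4\pi(1+\sigma)}\int_r^s\frac{\dd y}{y\,\nu(y)}=\tau\sigma|P|^2\big(\nu(r)-\nu(s)\big)\,.
\]
Hence $\Sigma_s=(\nu(r)-\nu(s))\tilde D+O(D/\nu_0)$, which is the claim.
\end{proof}

Call a configuration a \emph{root} if no sharp move ends at it. Single legs, pairs $\{q,-q\}$, and configurations with $\rho<4\sqrt\kappa$ are roots.

\begin{lemma}\label{l:tree}
Let $m\geq2$ and let $f\in\fF_m$ be supported on roots. Define
\[
g=\sum_{n\geq0}g_n\,,\qquad g_n=(G^{-1}B_+^\sharp)^nG^{-1}f\,,\qquad H=\la f,G^{-1}f\ra\,.
\]
Then $g\in\fF_m$, and
\begin{equation}\label{e:tree}
(E-B^\sharp)g=f\,,\qquad\la g,Eg\ra=\la f,g\ra=H\,.
\end{equation}
Moreover, $g'=\mathbf 1_{\rho\le s}\,g$ satisfies $\la g',E_sg'\ra\le H$ for every $s\in[\sqrt\kappa,1]$.
\end{lemma}

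\begin{proof}
A sharp move multiplies $\rho$ by at least $4$, so the sum is finite. It creates at most two legs, in shells which were empty, so $g\in\fF_m$.

Each configuration is the end point of at most one sharp move. After a sharp splitting, the new legs are the two longest, and the ratio of their lengths is at least $3/4$. After a sharp addition, the new leg is the longest, and all others are at least four times shorter. So the end point determines the kind of move and the new legs, and hence the starting point. It follows that
\[
(B_+^\sharp)^*G^{-1}B_+^\sharp=\Sigma_1\,.
\]
Thus $(B_+^\sharp)^*g_{n+1}=\Sigma_1g_n$. Also $(B_+^\sharp)^*g_0=0$, because $f$ is supported on roots. Therefore
\[
(E-B^\sharp)g=Gg-B_+^\sharp g=Gg_0=f\,.
\]
For $n\ge1$, $g_n$ vanishes on roots, so $\la f,g\ra=H$. Testing the equation against $g$ and using the antisymmetry of $B^\sharp$ gives $\la g,Eg\ra=H$.

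Finally, sharp moves increase $\rho$. So $g'$ is what the same construction yields from $\mathbf 1_{\rho\le s}f$ if only the moves ending in $\{\rho\le s\}$ are kept. The same argument gives $\la g',E_sg'\ra=\la f,\mathbf 1_{\rho\le s}G^{-1}f\ra\le H$.
\end{proof}

\subsection{Upper and lower bounds}\label{s:bounds}

For $d=2$, we take $m=2$ and fix $\nu_0$ to be a large absolute constant. By Lemma~\ref{l:self},
\begin{equation}\label{e:Esize}
E\asymp\kappa+D\,,\qquad G\asymp\kappa+\ell(r)D\qquad\text{on }\fF_2\,.
\end{equation}
For $d\geq3$ we set $G=E=\kappa+D$. Since then $B^\sharp=0$, both \eqref{e:Esize} and \eqref{e:tree} hold with $g=G^{-1}f$. A single inequality now gives the upper and the lower bound.

\begin{proposition}\label{p:main}
Let $f$ be one of the following: $u_\alpha$ with $|k_\alpha|\le1$ and $\tau=0$; the stress $J$ with $\tau=0$; a component of $u(x=0)$ with $\tau=1$. Set $H=\la Qf,G^{-1}Qf\ra$. Then
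\[
\eps H\lesssim F\lesssim H/\eps\,.
\]
In the first case $H\asymp(\kappa+|k_\alpha|^2\ell(|k_\alpha|\vee\sqrt\kappa))^{-1}$. In the other two, $H\asymp\ell(\sqrt\kappa\vee M^{-1})$.
\end{proposition}

\begin{proof}
We begin with $H$. The first case is immediate from \eqref{e:Esize}. In the other two, Wick's theorem gives, respectively,
\[
H=\V^{-1}\sum_{|q|\le1}\frac{\Pi_q^{11}\Pi_q^{22}+(\Pi_q^{12})^2}{G(\{q,-q\})}\,,\qquad H=\V^{-1}\sum_{|q|\le1}\frac{\Pi_q^{ii}}{G(\{q\})}\,.
\]
Let $C'$ be a large constant. The shell $|q|\approx2^{-n}$ contributes an amount comparable to $2^{-n(d-2)}/\ell(2^{-n})$ if $n=0$ or $2^{-n}\geq\sqrt\kappa\vee(C'/M)$. All the remaining $q$ together contribute $O(1)$. Summing over $n$ gives the stated order. In particular $H\gtrsim1$ in these two cases, and
\begin{equation}\label{e:UV}
[(1-Q)f]^2\le\|S^{-1/2}(1-Q)f\|^2\lesssim\eps^{-1}\V^{-1}\sum_{|q|>1}|q|^{-2\theta}\lesssim H/\eps\,.
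\end{equation}
In the first case $(1-Q)f=0$.

The polynomial $Qf$ lies in $\fF_2$ and is supported on roots. Let $g$ be the test function built from it. By \eqref{e:tree} and \eqref{e:Esize},
\[
\|(\kappa+D)^{1/2}g\|^2\lesssim H\,.
\]
Take $\psi=g$ in \eqref{e:weak} and substitute $B^\sharp g=Eg-Qf$. This gives
\begin{equation}\label{e:identity}
H+\la w,f\ra=\big\la w,\,(\kappa+S)g+Eg+B^\flat g+(1-Q)f\big\ra\,.
\end{equation}
We bound the terms on the right one at a time.
\begin{itemize}
\item By \eqref{e:bare} and $S\le D/\eps$, we have $[(\kappa+S)g]^2\lesssim H/\eps$.
\item By Proposition~\ref{p:hormander}, \eqref{e:Esize} and \eqref{e:c}, we have $[Eg+QB^\flat g]^2\lesssim H/\eps$.
\item Since $(1-Q)B^\flat g=(1-Q)Bg$, this term obeys the same bound by \eqref{e:bare} and \eqref{e:b}.
\end{itemize}
Together with \eqref{e:UV}, the real part of \eqref{e:identity} yields
\[
H+F\lesssim\eps^{-1/2}\sqrt{HF}\,.
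\]
Dropping $H$ on the left gives the upper bound, and dropping $F$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:transport} and~\ref{thm:modes}]
The quantity $F=F(\kappa)$ is the real part of the Laplace transform of the stationary autocorrelation of $f$. So \eqref{e:GK} and Theorem~\ref{thm:modes} are contained in Proposition~\ref{p:main}; for the latter, choose a basis of $k^\perp$ containing $e$.

For \eqref{e:MSD}, let $f$ be $J$ or a component of $\tilde u(t,0)$, and let $\mathfrak m$ be the spectral measure of the corresponding real stationary process. The time integral of $f$ is $Y_t$, or one of its components. Its variance $v(t)$ and the function $F$ are given by
\[
v(t)=\int\frac{2-2\cos\zeta t}{\zeta^2}\,\mathfrak m(\dd\zeta)\,,\qquad F(\kappa)=\int\frac\kappa{\kappa^2+\zeta^2}\,\mathfrak m(\dd\zeta)\,.
\]
Comparing the integrands gives $v(t)\le5tF(1/t)$, which is the upper bound. For the lower bound, let $I=[-1/t,1/t]$ and $b\in(0,1]$. Then
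\[
v(t)\geq\tfrac12t^2\mathfrak m(I)\,,\qquad F(b/t)\le\frac tb\,\mathfrak m(I)+2bF(1/t)\,.
\]
Write $\ell_t=\ell(t^{-1/2}\vee M^{-1})$. Since $\ell$ is non-increasing, Proposition~\ref{p:main} gives $F(b/t)\gtrsim\eps\ell_t$ and $F(1/t)\lesssim\ell_t/\eps$. Taking $b$ to be a small multiple of $\eps^2$, we obtain $\mathfrak m(I)\gtrsim\eps^3\ell_t/t$.
\end{proof}

\subsection{Gaussian fluctuations}\label{s:gauss}

In the setting of Theorem~\ref{thm:gauss}, the test function becomes asymptotically exact. Assumption~\ref{a:gamma} holds with $\cO=\{1/2<|k|<1\}$ and $\eps=1/\nu_0$. We take $\tau=0$, and we use the strength $\nu_0$ of the thermostat as the parameter in Section~\ref{s:tree}. Here $Q=1$, and all limits are as $N\to\infty$.

\begin{proposition}\label{p:resolvent}
Fix $z>0$ and $n_1,\dots,n_j\in\Z^2\setminus\{0\}$. Let $f=|c\ra$ with $c=\{n_1/N,\dots,n_j/N\}$, and let $L_N=(N^2/\nu_N)L$. Then
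\[
\Big\|(z-L_N)^{-1}f-\Big(z+\sum_{i=1}^j|n_i|^2\Big)^{-1}f\Big\|\longrightarrow0\,.
\]
\end{proposition}

\begin{proof}
Let $\kappa=z\nu_N/N^2$ and $m=j\vee2$. For large $N$, $f$ is admissible and $c$ is a root, since $\rho(c)=o(\sqrt\kappa)$. Let $g$ and $H=1/G(c)$ be as in Lemma~\ref{l:tree}. By Lemma~\ref{l:self}, $E=\kappa+\nu_0D+O(D/\nu_0)$. Since $S\le\nu_0D$, \eqref{e:tree} gives
\begin{equation}\label{e:energy}
\|D^{1/2}g\|^2\lesssim H/\nu_0\,,\qquad\cE(g,g)\le(1+o(1))H\,.
\end{equation}
The identity \eqref{e:identity} can be written as
\begin{equation}\label{e:identity2}
H+\la w,f\ra=2\cE(w,g)+\la w,Rg\ra\,,\qquad R=E-\kappa-S+B^\flat\,.
\end{equation}
We claim that $[Rg]=o(\sqrt H)$. Let $s=\sqrt\delta$. For large $N$ we have $s/5>\delta\vee\sqrt\kappa$ and $\nu_0\delta\le1$. Split $g=g'+g''$, with $g'=\mathbf 1_{\rho\le s}\,g$.

For $g'$, Lemmas~\ref{l:self} and~\ref{l:tree} give $\|D^{1/2}g'\|^2\lesssim H/\nu(s)$. Moreover $|E-\kappa-S|\lesssim\nu_0D$. By Proposition~\ref{p:hormander} and \eqref{e:c},
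\[
[Rg']^2\lesssim\nu_0^3\,\|D^{1/2}g'\|^2\lesssim\frac{\nu_0^3}{\sqrt{\log(1/\delta)}}\,H=o(H)\,.
\]

For $g''$, note that only legs shorter than $\delta$ contribute to $\nu_0D-S$. On the support of $g''$ we thus have $\nu_0D-S\lesssim\nu_0\delta^2\le\nu_0\delta D\le D$, and so $|E-\kappa-S|\lesssim D$. A move $c_1\to c_2$ which is not sharp satisfies $\frac12\rho(c_1)\le\rho(c_2)\le5r(c_1)$. Hence $Rg''$ is supported in $\{\rho\geq s/5\}$. There the longest leg is damped, and $S\geq\nu_0\rho^2\gtrsim\nu_0(\kappa+D)$. By \eqref{e:bare}, \eqref{e:c} and \eqref{e:energy},
\[
[Rg'']^2\lesssim\nu_0^{-1}\|D^{1/2}g''\|^2\lesssim H/\nu_0^2\,.
\]
This proves the claim.

From \eqref{e:energy} and \eqref{e:identity2} we now get
\[
H+F\le2\Re\cE(w,g)+o(\sqrt{HF})\le(2+o(1))\sqrt{HF}\,.
\]
It follows that $F/H\to1$, and then that
\[
\kappa\|w-g\|^2\le\cE(w-g,w-g)=F+\cE(g,g)-2\Re\cE(w,g)=o(H)\,.
\]
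On the support of $g-g_0$ we have $D\geq\kappa$, so $\kappa\|g-g_0\|^2=o(H)$ by \eqref{e:energy}. Since $H\le1/\kappa$, we conclude that $\|\kappa w-\kappa f/G(c)\|\to0$.

Finally, $\kappa w=z(z-L_N)^{-1}f$. Also $\nu(\sqrt\kappa)/\nu_N\to1$, because $\nu_0^2=o(\log N)$. Therefore $\kappa/G(c)\to z/(z+\sum_i|n_i|^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Identify $u_{n/N}$ with $U_n$. Then $L^2(\mu)$ is the subspace of $L^2(\mu_\infty)$ generated by the modes $|n|\le N$, where $\mu_\infty$ is the stationary law of \eqref{e:stokes}. Wick monomials are eigenfunctions of the generator $L_\infty$ of \eqref{e:stokes}, with eigenvalues $-\sum_i|n_i|^2$, and they span a core.

By Proposition~\ref{p:resolvent}, for every polynomial $\varphi$ the functions $\varphi_N=(1-L_N)^{-1}(1-L_\infty)\varphi$ satisfy $\varphi_N\to\varphi$ and $L_N\varphi_N\to L_\infty\varphi$. For strongly continuous contraction semigroups, the existence of such approximations for all $\varphi$ in a core of the limiting generator implies strong convergence of the semigroups; this is the Trotter--Kato theorem \cite[Theorem 1.6.1]{EK}.

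Let $\Phi_1,\dots,\Phi_l$ be bounded functions of finitely many modes and let $t_1\le\dots\le t_l$. By the Markov property,
\[
\Ex\prod_{i=1}^l\Phi_i(U^N(t_i))=\big\la1,\ \Phi_1e^{(t_2-t_1)L_N}\Phi_2\cdots e^{(t_l-t_{l-1})L_N}\Phi_l\big\ra\,.
\]
The right-hand side converges to the same expression with $L_\infty$ in place of $L_N$, which completes the proof.
\end{proof}

\end{document}
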